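\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\St}{\mathcal{S}}

\begin{document}
\title[Asymptotic completeness in a critical space]{Asymptotic completeness for the energy subcritical nonlinear wave equation in a critical space without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global well-posedness, scattering and asymptotic completeness for large solutions of the defocusing wave equation on $\R^{1+3}$ with any power $3<p<5$. The data lie in a critical Banach space that is invariant under spacetime translations and is preserved by the nonlinear flow. No symmetry is assumed.
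\end{abstract}

\section{Introduction}
We consider real-valued solutions of
\begin{equation}\label{nlw}
u_{tt}-\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad 3<p<5,
\end{equation}
on $\R^{1+3}$. Put
\[
\sigma=\frac{2}{p-1}\in(\tfrac12,1),\qquad s=\frac32-\sigma .
\]
The map $u\mapsto\lambda^{\sigma}u(\lambda t,\lambda x)$ takes solutions to solutions, and a space of data whose norm it preserves is called critical. The basic example is $\HH=\dot H^{s}\times\dot H^{s-1}$. We write $\vec u=(u,u_t)$, denote the free evolution of pairs by $S(t)$, and set $Z(I)=L^{2(p-1)}(I\times\R^3)$.

\begin{theorem}\label{tlwp}
Data in $\HH$ give a unique maximal solution of \eqref{nlw}. If its $Z$ norm on the maximal interval is finite, then it is global and scatters in $\HH$. This is the case for small data.
\end{theorem}
\begin{proof}See \cite{LS}. The class of solutions is recalled in Section \ref{slocal}.\end{proof}

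It is conjectured that all data in $\HH$ scatter. Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved this for solutions that are assumed to stay bounded in $\HH$. Unconditional scattering was first obtained by Strauss \cite{St} for data with spatial decay. There is a complete scattering theory in spaces defined by the conformal energy \cite{GV,H}, and scattering is known under weaker weights \cite{Sh,Y}. These spaces are not critical, and their norms single out an origin. In critical spaces there are two results of Dodson, which follow his work on the radial cubic equation \cite{D1,D2}. Let
\[
\mathbf B=\dot B^{s+3/2}_{1,1}(\R^3)\times\dot B^{s+1/2}_{1,1}(\R^3)\subset\HH .
\]

\begin{theorem}\label{tdod}
The solution of \eqref{nlw} is global and scatters in $\HH$ if the data are
\begin{enumerate}
\item radial and in $\HH$, or
\item in $\mathbf B$.
\end{enumerate}
Its $Z(\R)$ norm is bounded in terms of $p$ and the corresponding norm of the data.
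\end{theorem}
\begin{proof}See \cite{D3} for (1) and \cite{D4} for (2).\end{proof}

As is pointed out in \cite{D4}, each hypothesis restricts where the solution can concentrate: to the line $x=0$ in the first case, and to the slice $t=0$ in the second. In particular, $\mathbf B$ is not preserved even by the free flow. For a nonzero pair with smooth Fourier transform supported in an annulus, the dispersive estimate and conservation of energy give $\|S(t)\vec\phi\|_{\mathbf B}\gtrsim|t|$, and by scaling $S(t)$ is unbounded on $\mathbf B$ for every $t\ne0$. So \eqref{nlw} is not a dynamical system on $\mathbf B$.

We remove the restriction on where concentration takes place.

\begin{definition}
$\X$ is the space of pairs $\vec\phi=\sum_jS(t_j)\vec\phi_j$, where the $t_j\in\R$ are arbitrary and $\sum_j\|\vec\phi_j\|_{\mathbf B}<\infty$. The norm $\|\vec\phi\|_\X$ is the infimum of this sum over all such representations.
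\end{definition}

This is a Banach space with $\mathbf B\subset\X\subset\HH$. Scaling, spatial translations, time reversal and $S(t)$ are isometries of $\X$. A free wave with data in $\X$ may focus at a dense set of points of spacetime and be unbounded near each of them.

\begin{theorem}\label{tmain}
Let $3<p<5$ and $\|\vec u(0)\|_\X\le A$. Then the solution of \eqref{nlw} is global, $\vec u\in C(\R;\X)$, and the following hold.
\begin{enumerate}
\item The solution obeys
\[
\|u\|_{Z(\R)}+\|u\|_{L_t^{(p-1)/2}L_x^\infty}+\|f(u)\|_{L^1_t\dot B^{s+1/2}_{1,1}}+\sup_t\|\vec u(t)\|_\X\le C(p,A),
\]
and the map $\vec u(0)\mapsto\vec u$ is continuous from $\X$ to $L^\infty(\R;\X)$.
\item There are $\vec u_\pm\in\X$ such that $\|\vec u(t)-S(t)\vec u_\pm\|_\X\to0$ as $t\to\pm\infty$.
\item The maps $\vec u(0)\mapsto\vec u_\pm$ are homeomorphisms of $\X$ onto $\X$. They and their inverses are bounded on bounded sets.
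\end{enumerate}
\end{theorem}

In particular the scattering operator $\vec u_-\mapsto\vec u_+$ is a homeomorphism of $\X$. As far as we know, this is the first large data asymptotic completeness theorem for \eqref{nlw} in a critical space without symmetry. It contains part (2) of Theorem \ref{tdod}, which we do not use.

\begin{remark}
Theorem \ref{tmain} falls short of the conjecture in $\HH$. The space $\X$ is a dense proper subspace of $\HH$, because its concentrating pieces are summed in $\ell^1$ rather than $\ell^2$. It does not contain all radial data in $\HH$. The constant $C(p,A)$ comes from compactness and is not explicit.
\end{remark}

\subsection{Outline of the proof}
Section \ref{slocal} shows that a solution with finite $Z$ norm stays in $\X$. The fundamental solution in three dimensions is positive, so a potential that is integrable over light cones acts boundedly on $L^1$ sources. For time-independent potentials this is the role of the Kato class in \cite{BeG}. We show that $|u|^{p-1}$ is such a potential, and we estimate second differences of $f(u)$ by those of $u$.

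To bound the $Z$ norm we write $u=v+w$. Here $w$ is a small solution in $\X$ and $v$ has compactly supported data. Splittings of this kind go back to \cite{KPV} and are central to \cite{D1,D2,D3,D4}. In \cite{D4} the rough part obeys a dispersive estimate at all positive times, and nothing similar is true of $w$. Instead we use the conformal energy of $v$ relative to $w$, a conformal version of the relative energy of Struwe \cite{Str}.

The function $w$ is an average of waves carried by thin shells around light cones with arbitrary vertices. Each of these waves produces two errors. The first is bounded by the flux of the conformal energy through the wave's own cone. The second is the mass of $v$ in the shell, which we bound with the loss of one logarithm. Both bounds are linear in the conformal energy. Gronwall's inequality therefore gives growth of order $t^{C\epsilon}$ at most, however large $v$ is (Section \ref{sconf}). This is slow enough for scattering (Section \ref{sscat}). The shell estimate is proved in Section \ref{sshell}, and Section \ref{sprof} makes the bounds uniform.

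Implicit constants depend only on $p$.

\section{Local behavior of solutions in $\X$}\label{slocal}
Let $\kappa=s+\frac12=2-\sigma\in(1,\frac32)$, and set
\[
\mathcal B=\dot B^\kappa_{1,1}(\R^3)\subset\dot H^{s-1},\qquad\N(I)=L^1(I;\mathcal B),\qquad\N=\N(\R).
\]
Write $\delta_h^2g(x)=g(x+h)-2g(x)+g(x-h)$. We use two standard facts about Besov spaces \cite{T,FJ}. First, if $g\in L^a$ for some $1\le a<\infty$, then
\begin{equation}\label{diff}
\|g\|_{\mathcal B}\sim\int_{\R^3}\|\delta^2_hg\|_{L^1}\frac{dh}{|h|^{3+\kappa}} .
\end{equation}
Second, call $a$ an atom if it is supported in the unit ball and $\|a\|_{C^{10}}\le1$. For $m=0,1$, every $g\in\dot B^{\kappa+1-m}_{1,1}$ can be written with atoms $a_j$ as
\begin{equation}\label{atoms}
g=\sum_jc_jd_j^{-\sigma-m}a_j\Big(\frac{x-y_j}{d_j}\Big),\qquad\sum_j|c_j|\lesssim\|g\|_{\dot B^{\kappa+1-m}_{1,1}} .
\end{equation}

Let $G_+$ and $G_-$ be the retarded and advanced inverses of $\Box=\partial_t^2-\Delta$. They are convolutions with positive measures on the light cone, and they are adjoint to each other. Put
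\[
GH=(G_+-G_-)H=\int_\R\frac{\sin((t-t')|\nabla|)}{|\nabla|}H(t')\,dt' .
\]
This is a free wave. We identify a free wave with its data at $t=0$.

\begin{lemma}\label{lX}
We have $\X=G\N$, and $\|\vec\phi\|_\X\sim\inf\{\|H\|_\N:GH=\vec\phi\}$. Pairs in $C_c^\infty\times C_c^\infty$ are dense in $\X$, and $S(t)$ is strongly continuous on $\X$.
\end{lemma}
\begin{proof}
Let $\phi$ be a free wave whose data are atoms. Take a smooth $\chi(t)$ equal to $0$ for $t<-1$ and to $1$ for $t>1$. Then $H=\Box(\chi\phi)$ has compact support, $\|H\|_\N\lesssim1$, and $GH=\phi$. By \eqref{atoms}, scaling and translation, this gives $\X\subset G\N$.

Conversely, let $P_N$ be the Littlewood--Paley projections. Then
\[
GH=\sum_{N,k}S(-k/N)\int_{k/N}^{(k+1)/N}S(k/N-t)(0,P_NH(t))\,dt .
\]
For $|\tau|\le1/N$, the operator $S(\tau)$ is uniformly bounded on $\mathbf B$ at frequency $N$. Hence $\|GH\|_\X\lesssim\|H\|_\N$. The last two claims follow because $C_c^\infty(\R^4)$ is dense in $\N$ and time translation is strongly continuous on $\N$.
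\end{proof}

An \emph{elementary wave} with center $(t_0,y)$ and width $d$ is a free wave $\phi$ with
\[
\vec\phi(t_0)=\big(0,\,d^{-\sigma-1}a((x-y)/d)\big),\qquad a\text{ an atom}.
\]
Any $H\in\N$ is a sum $\sum_k1_{E_k}(t)g_k$ with $\sum_k|E_k|\|g_k\|_{\mathcal B}\le2\|H\|_\N$. Applying \eqref{atoms} to each $g_k$, we obtain elementary waves $\phi_\alpha$ with centers $(t_\alpha,y_\alpha)$ and a positive measure $\mu$ of total mass $\lesssim\|H\|_\N$ such that
\begin{equation}\label{super}
GH=\int\phi_\alpha\,d\mu(\alpha),\qquad G_+H=\int1_{t>t_\alpha}\phi_\alpha\,d\mu(\alpha).
\end{equation}
By Kirchhoff's formula, an elementary wave is supported at time $t$ in the shell
\[
\Sigma_t=\{x:\big||x-y|-|t-t_0|\big|\le d\},
\]
and it satisfies
\begin{equation}\label{elem}
|\phi|+d|\partial\phi|\lesssim d^{-\sigma}R^{-1},\qquad R=R(t)=1+|t-t_0|/d .
\end{equation}
Since $\sigma<1$, the functions $\phi$ and $\partial\phi$ are bounded in $L^1_{\rm loc}(\R^4)$ uniformly in all parameters. Also $\phi(t_0)=0$. So \eqref{super} may be differentiated once under the integral sign.

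Next we recall the theory in $\HH$ \cite{LS}. Let
\[
Y=L_t^{2/s}L_x^{2/(1-s)},\qquad Y_*=L_t^{2/(1+s)}L_x^{2/(2-s)},
\]
\[
\|u\|_{\St}=\|u\|_Y+\|u\|_Z+\Big(\sum_N\|P_N\vec u\|_{L^\infty_t\HH}^2\Big)^{1/2}.
\]
The Strichartz estimates, the Littlewood--Paley inequality and H\"older's inequality give
\begin{equation}\label{stri}
\begin{aligned}
\|u\|_{\St(I)}&\lesssim\|\vec u(t_0)\|_\HH+\|\Box u\|_{Y_*(I)},\\
\|f(u)-f(\tilde u)\|_{Y_*}&\lesssim(\|u\|_Z+\|\tilde u\|_Z)^{p-1}\|u-\tilde u\|_Y .
\end{aligned}
\end{equation}
We consider the integral equation
\begin{equation}\label{duh}
\vec u(t)=S(t)\vec\phi-\int_{t_0}^tS(t-t')(0,f(u(t')))\,dt',\qquad t_0\in[-\infty,\infty].
\end{equation}
A solution is required to lie in $C_t\HH$, and in $\St(J)$ for every interval $J$ joining $t_0$ to a point of its domain. The following are the usual consequences of \eqref{stri}.
\begin{enumerate}
\item[(i)] Suppose $\|\vec\phi\|_\HH\le M$ and the free wave has $Z(I)$ norm at most $\eta\le\eta_0(M)$. Then the Picard iterates for \eqref{duh} have $Z(I)$ norm at most $2\eta$ and $\St(I)$ norm $\lesssim M$, and they converge in $\St(I)$.
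\item[(ii)] The $\St(I)$ norm of a solution is bounded in terms of $\|\vec\phi\|_\HH$ and its $Z(I)$ norm.
\item[(iii)] Suppose $\|\tilde u\|_{(Y\cap Z)(I)}\le M$, and $\tilde u$ solves \eqref{duh} after $\vec\phi$ is changed by at most $\eta$ in $\HH$ and $f(\tilde u)$ by at most $\eta$ in $Y_*$. If $\eta\le\eta_0(M)$, then the exact solution exists on $I$ and $\|u-\tilde u\|_{\St(I)}\le C(M)\eta$.
\end{enumerate}

We also need the trace inequalities on a sphere of arbitrary center and radius,
\begin{equation}\label{trace}
\int_{|x-y|=\varrho}g^2\,dS\lesssim\min\big\{\|g\|_{L^2}\|\nabla g\|_{L^2},\ \varrho\|\nabla g\|_{L^2}^2\big\}.
\end{equation}
They follow by integrating along rays from $y$.

Define $\K_I(u)=\|(G_++G_-)(1_I|u|^{p-1})\|_{L^\infty(\R^4)}$. By duality,
\begin{equation}\label{module}
\int_I\int|u|^{p-1}(G_++G_-)|H|\,dx\,dt\le\K_I(u)\|H\|_{L^1(\R^4)} .
\end{equation}

\begin{lemma}\label{lkato}
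For every $u\in\St(I)$ we have $\K_I(u)\lesssim\|u\|_{Z(I)}^{p-3}\|u\|_{\St(I)}^2$.
\end{lemma}
\begin{proof}
We must bound the integral of $|u|^{p-1}|t-t_0|^{-1}\,dS\,dt$ over the cone $|x-y|=|t-t_0|$, $t\in I$. Let $c_N=N^s\|P_Nu\|_{L^\infty_tL^2_x}$ and $a=\frac{p-3}{2(p-1)}\in(0,\frac14)$. For $|t-t_0|\sim\varrho$, \eqref{trace} gives
\[
\int_{|x-y|=|t-t_0|}|P_Nu|^2\,dS\lesssim N^{1-2s}\min(1,N\varrho)\,c_N^2 .
\]
Bernstein's and H\"older's inequalities give
\[
\frac1\varrho\int_{t\in I,\ |t-t_0|\sim\varrho}\|P_Nu(t)\|_{L^\infty}^{p-3}\,dt\lesssim N^{3a}\varrho^{-a}\|u\|_{Z(I)}^{p-3}.
\]
Since $1-2s=-4a$, the integral of $|P_Nu|^{p-1}$ over this part of the cone is
\[
\lesssim\min\big(N\varrho,(N\varrho)^{-1}\big)^{a}c_N^2\|u\|_{Z(I)}^{p-3}.
\]
Take $(p-1)$-th roots and sum in $N$. Then apply Young's inequality in $\ell^{p-1}$ over dyadic $\varrho$.
\end{proof}

The next lemma controls the quadratic part of $\delta_h^2f(u)$ by the second difference of $u$. Let $\gamma(u)=|u|^{p-2}u$ and
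\[
q_h(u)=\sum_\pm\big(\gamma(u(x\pm h))-\gamma(u(x))\big)\big(u(x\pm h)-u(x)\big)\ge0 .
\]

\begin{lemma}\label{ltame}
Let $u\in\dot H^s$ and $|u|^{p-1}\delta_h^2u\in L^1$. Then $\delta_h^2f(u)=f'(u)\delta_h^2u+\Xi_h(u)$, where
\begin{equation}\label{parts}
|\Xi_h(u)|\lesssim q_h(u),\qquad\int q_h(u)\,dx=-2\int\gamma(u)\delta_h^2u\,dx .
\end{equation}
In particular $\|\delta_h^2f(u)\|_{L^1}\lesssim\int|u|^{p-1}|\delta_h^2u|\,dx$.
\end{lemma}
\begin{proof}
The pointwise bound follows from Taylor's formula and
\[
(\gamma(a)-\gamma(b))(a-b)\sim(|a|+|b|)^{p-2}(a-b)^2 .
\]
The identity is summation by parts. To justify it, insert a cutoff at radius $\varrho\gg|h|$. Since $u\in L^{3(p-1)/2}$, the error is
\[
\lesssim|h|\varrho^{-1}\int_{|x|\lesssim\varrho}|u|^p\,dx\lesssim|h|\varrho^{-\sigma}\|u\|_{\dot H^s}^p,
\]
which tends to zero as $\varrho\to\infty$.
\end{proof}

\begin{theorem}\label{tpers}
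Let $u$ solve \eqref{duh} on an interval $I$, with $\|\vec\phi\|_\X\le A$ and $\|u\|_{Z(I)}\le\Theta$. Then
\[
\|f(u)\|_{\N(I)}\le C(A,\Theta)\|\vec\phi\|_\X .
\]
If $\vec\phi_n\to\vec\phi$ in $\X$, then the corresponding solutions $u_n$ exist on $I$ for large $n$, and $f(u_n)\to f(u)$ in $\N(I)$.
\end{theorem}
\begin{proof}
By (ii), $\|u\|_{\St(I)}\le M=M(A,\Theta)$. Split $I$ into $C(\Theta,\eta)$ intervals on which the $Z$ norm of $u$ is at most $\eta$, with $\eta$ small depending on $M$. By Lemma \ref{lX} and induction, it suffices to treat one such interval $J$ with endpoint $t_0$. Write $\vec\phi=GH$ with $\|H\|_\N\lesssim\|\vec\phi\|_\X$.

By \eqref{stri}, the free wave has $Z(J)$ norm at most $2\eta$. By (i) and Lemma \ref{lkato}, $u$ and all its Picard iterates $u^{(k)}$ have $\K_J\le\eta'$, where $\eta'$ is as small as we like. Positivity of $G_\pm$ gives
\[
|\delta_h^2u^{(k+1)}|\le(G_++G_-)\big(|\delta_h^2H|+1_J|\delta_h^2f(u^{(k)})|\big).
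\]
Lemma \ref{ltame} and \eqref{module} then yield
\[
\|\delta_h^2f(u^{(k+1)})\|_{L^1(J\times\R^3)}\le C\eta'\big(\|\delta_h^2H\|_{L^1}+\|\delta_h^2f(u^{(k)})\|_{L^1(J\times\R^3)}\big).
\]
Start from $u^{(0)}=0$ and take $C\eta'\le\frac12$. Induction and Fatou's lemma give
\begin{equation}\label{perh}
\|\delta_h^2f(u)\|_{L^1(J\times\R^3)}\le\|\delta_h^2H\|_{L^1(\R^4)} .
\end{equation}
Integrating in $h$ and using \eqref{diff} proves the first claim.

For the second, write $\vec\phi_n=GH_n$ with $H_n\to H$ in $\N$. By (iii), $u_n\to u$ in $\St$. Hence $\K_J(u_n-u)\to0$, and the bounds above hold for $u_n$ when $n$ is large. It suffices to argue along a subsequence for which $u_n\to u$ almost everywhere and $\sum_n\|H_n-H\|_\N<\infty$. For almost every $h$ we then have $\delta_h^2H_n\to\delta_h^2H$ in $L^1$. Fix such an $h$ and put
\[
D=\limsup_n\|\delta_h^2(f(u_n)-f(u))\|_{L^1(J\times\R^3)}<\infty .
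\]
By \eqref{module},
\[
\limsup_n\iint|u_n|^{p-1}|\delta_h^2(u_n-u)|\le\eta'D,\qquad\iint|u_n-u|^{p-1}|\delta_h^2u|\to0 .
\]
It follows that, for $\Gamma=f'$ and for $\Gamma=\gamma$,
\[
\limsup_n\|\Gamma(u_n)\delta_h^2u_n-\Gamma(u)\delta_h^2u\|_{L^1}\lesssim\eta'D .
\]
Apply Fatou's lemma to $C(q_h(u_n)+q_h(u))-|\Xi_h(u_n)-\Xi_h(u)|\ge0$, and use \eqref{parts}. This gives
\[
\limsup_n\|\Xi_h(u_n)-\Xi_h(u)\|_{L^1}\lesssim\limsup_n\iint\big(q_h(u_n)-q_h(u)\big)\lesssim\eta'D .
\]
Thus $D\lesssim\eta'D$, and so $D=0$. By \eqref{perh} we may use dominated convergence in $h$, which completes the proof.
\end{proof}

\section{Growth of the relative conformal energy}\label{sconf}
In this section the initial time is $t=2$. Fix $\vec v_0\in C_c^\infty\times C_c^\infty$ supported in the unit ball. Let $\vec w_0\in C_c^\infty\times C_c^\infty$ satisfy $\|\vec w_0\|_\X\le\epsilon$, where $\epsilon$ is small and depends only on $p$. Let $w$ and $u$ solve \eqref{nlw} with data $\vec w_0$ and $\vec w_0+\vec v_0$. These are global $C^2$ solutions \cite{J}. By finite speed of propagation, $v=u-w$ is supported in
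\[
r=|x|\le t-1\qquad(t\ge2).
\]
The letter $C_0$ denotes constants that depend only on $p$ and $\vec v_0$.

By the small data theory and Theorem \ref{tpers}, $\|w\|_{\St(\R)}+\|f(w)\|_\N\lesssim\epsilon$. For $t\ge2$ we have $w=GH-G_+(1_{t>2}f(w))$ with $\|H\|_\N\lesssim\epsilon$. So $w$ is a superposition of elementary waves as in \eqref{super}, with total mass $\lesssim\epsilon$.

Let $F(u)=|u|^{p+1}/(p+1)$ and define
\[
W=F(v+w)-F(w)-f(w)v,\qquad\E=\partial_wW=f(v+w)-f(w)-f'(w)v .
\]
Then $\Box v+\partial_vW=0$. Taylor's formula gives
\[
W\sim(|v|+|w|)^{p-1}v^2,\qquad|\E|\lesssim(|v|+|w|)^{p-2}v^2 .
\]
Consequently, for every $\eta>0$,
\begin{equation}\label{young}
|\E|\lesssim\eta^{-1}W+\eta^{p-2}v^2 .
\end{equation}

We regard $K=(t^2+r^2)\partial_t+2tx\cdot\nabla$ also as the vector field $(K^0,\vec K)=(t^2+r^2,2tx)$, and we put $\LL=K+2t$. With $\Lambda=t^2-r^2$ and $\psi=\Lambda v$, define
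\[
J=\Lambda^{-2}\Big[(K\psi)(\psi_t,-\nabla\psi)-\tfrac12(\psi_t^2-|\nabla\psi|^2)K\Big].
\]
This is the usual energy current after conformal inversion. Since $K$ is future timelike on the support of $v$, we have $J^0\ge|\vec J|$. Using $K\Lambda=2t\Lambda$, one computes $\operatorname{div}J=\LL v\,\Box v$ and
\[
J^0=\tfrac14A_+^2+\tfrac14A_-^2+\frac{t^2+r^2}{2r^2}|\nabla_\omega v|^2,\qquad A_\pm=(t\pm r)(v_t\pm v_r)+2v .
\]
Here $\operatorname{div}$ is the spacetime divergence, and $\nabla_\omega$ is the gradient on the unit sphere. Homogeneity gives $v\partial_vW+w\E=(p+1)W$, and $\operatorname{div}K=8t$. Multiplying the equation for $v$ by $\LL v$ therefore yields
\begin{equation}\label{ident}
\operatorname{div}(J+WK)+2(p-3)tW=\E\,\LL w .
\end{equation}

Set
\[
Q(t)=\int(J^0+K^0W)\,dx,\qquad M(T)=Q(2)+\int_2^T\!\!\int|\E||\LL w|\,dx\,dt .
\]
Since $w(2)$ is bounded in $L^{3(p-1)/2}$, we have $Q(2)\le C_0$. Let $\tau$ be a $1$-Lipschitz function on $\R^3$. Integrate \eqref{ident} over the region $2<t<\min(T,\tau(x))$. All boundary terms on top of the region are nonnegative, so
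\begin{equation}\label{flux}
Q(T)\le M(T),\qquad\int_{2<\tau(x)<T}\big[(K^0-\vec K\cdot\nabla\tau)W\big](\tau(x),x)\,dx\le M(T).
\end{equation}

The quantity $Q$ is coercive:
\begin{equation}\label{coer}
\int\Big[\frac{t^2}{r^2}\big(v^2+|\nabla_\omega v|^2\big)+(t-r)^2|\partial v|^2+(tv_t+rv_r)^2+t^2W\Big]dx\lesssim Q(t).
\end{equation}
Indeed, $2\psi_r=(t-r)A_+-(t+r)A_-$, so $\int\psi_r^2\,dx\lesssim t^2Q$. The function $r\psi$ vanishes at $r=0$ and at $r=t$. Hardy's inequality at both ends gives
\[
\int\Lambda^2\big(r^{-2}+(t-r)^{-2}\big)v^2\,dx\lesssim t^2Q .
\]
The weight on the left is at least $t^4/(2r^2)$, which bounds the first term of \eqref{coer}. In particular $\|v\|_{L^2}^2\lesssim Q$. The other terms now follow from the formula for $J^0$.

We need one more estimate. Its proof is postponed to Section \ref{sshell}.

\begin{theorem}[Mass in a shell]\label{tshell}
Let $t\ge2$ and $0<d\le t$, and let $(t_0,y)$ be arbitrary. Put
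\[
\ell=1+d+|y|+\big|t-|t-t_0|\big| .
\]
Then, with $\Sigma_t$ and $R$ as in \eqref{elem},
\[
\int_{\Sigma_t}v(t,x)^2\,dx\lesssim\frac{d^2R\log(tR)}{t\min(t,\ell)}\,Q(t).
\]
\end{theorem}

\begin{lemma}\label{lone}
For every elementary wave $\phi$ there is a function $k\ge0$ with $\int_2^\infty k\,dt\lesssim1$ such that, for all $T\ge2$,
\[
\int_2^T\!\!\int|\E||\LL\phi|\,dx\,dt\lesssim M(T)+\int_2^T\Big(\frac1t+k(t)\log t\Big)Q(t)\,dt .
\]
\end{lemma}
\begin{proof}
We first prove two pointwise bounds for $\LL\phi$ in the region $r\le t$. For $R\ge4$ and $x\in\Sigma_t$, let
\[
e=\operatorname{sgn}(t-t_0)\frac{x-y}{|x-y|},\qquad b=K^0-\vec K\cdot e\ge0 .
\]
Put $b=0$ when $R<4$. The components of $(t-t_0)\nabla\phi+(x-y)\phi_t$ are free waves, and they are $O(d^{-\sigma}R^{-1})$ for the same reason as in \eqref{elem}. Hence $|\nabla\phi+e\phi_t|\lesssim d^{-\sigma-1}R^{-2}$ for $R\ge4$. Since $\LL\phi=b\phi_t+\vec K\cdot(\nabla\phi+e\phi_t)+2t\phi$ there, we obtain
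\begin{equation}\label{L1}
|\LL\phi|\lesssim d^{-\sigma-1}R^{-1}\big(b+t^2R^{-1}+td\big).
\end{equation}
For $R<4$ this bound is immediate from \eqref{elem}.

Next, $\LL\phi$ is itself a free wave, and its data at time $t_0$ are supported in $|x-y|\le d$. Let $\beta=t_0^2+|y|^2+d^2$. After rescaling by $d$ about $(t_0,y)$, the operator $d\LL$ has polynomial coefficients of size $O(\beta)$. Kirchhoff's formula and \eqref{elem} therefore give
\begin{equation}\label{L2}
|\LL\phi|\lesssim d^{-\sigma-1}R^{-1}\min(t^2+td,\beta).
\end{equation}

Apply \eqref{young} with $\eta=(dR)^{-\sigma}$. Use \eqref{L1} for the $W$ term and \eqref{L2} for the $v^2$ term. Put $\nu=1-\sigma>0$, so that $\sigma(p-2)=1+\nu$. We find
\begin{equation}\label{three}
|\E||\LL\phi|\lesssim1_{\Sigma_t}\Big[\frac{bW}{d}+\Big(\frac{t^2W}{dR^{1+\nu}}+\frac{t^2W+v^2}{t}\Big)+1_{d\le t}\frac{\min(t^2,\beta)}{d^3R^{2+\nu}}v^2\Big].
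\end{equation}

The part of the shell where $R\ge4$ is foliated by the cones $t=t_0\pm(|x-y|+c)$, $|c|\le d$. On each of them $\nabla\tau=e$. By \eqref{flux}, the first term of \eqref{three} contributes at most $4M(T)$.

By \eqref{coer} and Theorem \ref{tshell}, the remaining terms have spatial integral $\lesssim(t^{-1}+k\log t)Q$, where
\[
k(t)=\frac{1+\log R}{dR^{1+\nu}}\,(1+m(t)),\qquad m(t)=1_{d\le t}\frac{\min(t^2,\beta)}{t\min(t,\ell)} .
\]
The first factor of $k$ has bounded integral. If $\ell\ge t/2$, then $m\le2$. If $\ell<t/2$ and $t\ge t_0$, then $\ell=1+d+|y|+|t_0|\ge\beta^{1/2}$, so $m\le1$.

It remains to consider $\ell<t/2$ and $t<t_0$. Then $\ell\ge d+|2t-t_0|$, and $t\sim t_0\sim dR$. Also $m\le t/\ell$. With $R_0=t_0/d\gtrsim1$, the integral of $k$ over these times is
\[
\lesssim R_0^{-\nu}\log(2+R_0)\int_0^{t_0}\frac{dt}{d+|2t-t_0|}\lesssim R_0^{-\nu}\log^2(2+R_0)\lesssim1 .\qedhere
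\]
\end{proof}

\begin{theorem}\label{tgrow}
There is $C_1=C_1(p)$ such that $Q(t)\le C_0t^{C_1\epsilon}$ for all $t\ge2$.
\end{theorem}
\begin{proof}
By \eqref{super}, $|\LL w|\le\int|\LL\phi_\alpha|\,d\mu$, where $\mu$ has mass $\lesssim\epsilon$. Lemma \ref{lone} and \eqref{flux} give
\[
M(T)\le Q(2)+C\epsilon M(T)+\int_2^T\Big(\frac{C\epsilon}t+\bar k(t)\log t\Big)M(t)\,dt,\qquad\int_2^\infty\bar k\,dt\le C\epsilon .
\]
The solutions are classical, so $M$ is finite and continuous. For $C\epsilon\le\frac12$ we may absorb the second term. Gronwall's inequality then gives $M(T)\le2Q(2)T^{4C\epsilon}$.
\end{proof}

\section{Proof of global well-posedness and scattering}\label{sscat}
We keep the setting of Section \ref{sconf} and prove that
\begin{equation}\label{apriori}
\|u\|_{Z([2,\infty))}\le C_0 .
\end{equation}

Since $t-r\ge1$ on the support of $v$, \eqref{coer} bounds $v$, $\partial v$ and $Dv=tv_t+x\cdot\nabla v$ in $L^2$ by $CQ^{1/2}$. Moreover
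\[
tv_t=Dv+3v-\nabla\cdot(xv),
\]
and $\|g\|_{\dot H^{-1}}\lesssim t\|g\|_{L^2}$ when $g$ is supported in $|x|\le t$. Hence $\|v_t\|_{\dot H^{-1}}\lesssim Q^{1/2}$. By interpolation and Theorem \ref{tgrow},
\begin{equation}\label{two}
\|\vec u(t)\|_\HH\le C_0t^{C_1\epsilon},\qquad\|v(t)\|_{L^{p+1}}\le C_0t^{-\frac3{2(p+1)}},
\end{equation}
provided $C_1\epsilon\le\frac12$.

Let $q_0=(p^2-1)/(5-p)$ and $V=L_t^{q_0}L_x^{p+1}$. The norms of $V$, $Z$ and $Y$ all scale critically. Because $p>3$, we have $2/s<2(p-1)<q_0$. So for some $\theta=\theta(p)\in(0,1)$,
\[
\|v\|_Z\le\|v\|_V^\theta\|v\|_Y^{1-\theta}.
\]
Also $q_0>p+1$, so \eqref{two} gives
\begin{equation}\label{tail}
\|v\|_{V([T,\infty))}\le C_0T^{-\frac1{2(p+1)}} .
\end{equation}

We claim that there is $\eta_1=\eta_1(p)>0$ with the following property. If $I\subset[2,\infty)$ is an interval with left endpoint $T$ and
\begin{equation}\label{crit}
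\|v\|_{V(I)}^\theta\big(1+\|\vec u(T)\|_\HH\big)\le\eta_1,
\end{equation}
then $\|u\|_{Z(I)}\le1$.

To see this, fix a small $\eta_2=\eta_2(p)$. If $\|u\|_{Z([T,T'])}\le2\eta_2$ for some $T'\in I$, then \eqref{stri} gives $\|u\|_{Y([T,T'])}\lesssim\|\vec u(T)\|_\HH$. Therefore, on $[T,T']$,
\[
\|u\|_Z\le\|w\|_Z+\|v\|_V^\theta\big(\|u\|_Y+\|w\|_Y\big)^{1-\theta}\le C\epsilon+C\eta_1\le\eta_2,
\]
provided $\epsilon$ and $\eta_1$ are small. The claim follows by continuity in $T'$.

Now fix $\epsilon$ so that also $C_1\epsilon<\theta/(2(p+1))$. By \eqref{two} and \eqref{tail}, condition \eqref{crit} holds on $[T,\infty)$ for some $T\le C_0$. By \eqref{two}, the interval $[2,T]$ is a union of at most $C_0$ intervals on which it also holds. This proves \eqref{apriori}.

\begin{theorem}\label{tqual}
For every $\vec\phi\in\X$ and every $t_0\in[-\infty,\infty]$, equation \eqref{duh} has a unique global solution. It satisfies $u\in\St(\R)$ and $f(u)\in\N$.
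\end{theorem}
\begin{proof}
First let $t_0$ be finite, so that $\vec u(t_0)\in\X$. By Lemma \ref{lX}, we can write $\vec u(t_0)=\vec v_0+\vec w_0$ with $\vec v_0$ smooth and compactly supported and $\|\vec w_0\|_\X<\epsilon$. After a rescaling and a time translation, $t_0=2$ and $\vec v_0$ is supported in the unit ball.

Approximate $\vec w_0$ in $\X$ by smooth compactly supported pairs. The corresponding solutions obey \eqref{apriori} with one constant $C_0$. By (ii) and (iii), $u$ exists on $[2,\infty)$ and has finite $\St$ norm there. Time reversal gives the other half-line, and Theorem \ref{tpers} gives $f(u)\in\N$.

If $t_0=\pm\infty$, then (i) gives a solution near $t_0$. By Theorem \ref{tpers} and Lemma \ref{lX}, its data at a finite time lie in $\X$. The first case now applies. Uniqueness follows from (iii).
\end{proof}

\section{The mass in a shell}\label{sshell}
The logarithm in Theorem \ref{tshell} comes from the following inequality on the cylinder $\R\times S^2$.

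\begin{lemma}\label{lcyl}
Let $E\subset I\times S^2$, where $I$ is an interval of length at most $\delta$. Suppose that each slice $\{\omega:(r,\omega)\in E\}$ has area at most $\alpha$. Then
\[
\int_Eg^2\,dr\,d\omega\lesssim\alpha\log(2+\delta^2/\alpha)\,\|g\|_{H^1(\R\times S^2)}^2 .
\]
\end{lemma}
\begin{proof}
Split $g=\sum_Lg_L$ over dyadic $L\ge1$, where $g_L$ contains the spherical harmonics of degree $n$ with $L\le n+1<2L$. Let $e_L=\|g_L\|_{H^1}$, so that $\sum e_L^2=\|g\|_{H^1}^2$. We have
\[
\|g_L\|_{L^2}\lesssim L^{-1}e_L,\qquad\|g_L(r)\|_{L^\infty(S^2)}\lesssim L\|g_L(r)\|_{L^2(S^2)},
\]
and
\[
\sup_r\|g_L(r)\|_{L^2(S^2)}^2\le2\|g_L\|_{L^2}\|\partial_rg_L\|_{L^2}\lesssim L^{-1}e_L^2 .
\]
Together these give
\[
\int_Eg_L^2\,dr\,d\omega\lesssim\min(L^{-2},\,\alpha,\,\alpha\delta L)\,e_L^2 .
\]
The sum of the minimum over $L$ is $\lesssim\alpha\log(2+\delta^2/\alpha)$. The triangle and Cauchy--Schwarz inequalities finish the proof.
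\end{proof}

\begin{proof}[Proof of Theorem \ref{tshell}]
Write $\varrho=|t-t_0|$. The shell $\Sigma_t$ is a union of spheres about $y$. Their radii are at most $\varrho+d=dR$ and fill an interval of length at most $2d$. So \eqref{trace} gives
\begin{equation}\label{sh}
\int_{\Sigma_t}g^2\,dx\lesssim d\min\big\{\|g\|_{L^2}\|\nabla g\|_{L^2},\ dR\|\nabla g\|_{L^2}^2\big\}.
\end{equation}
At least one of the following three cases occurs.

\medskip
\noindent\textbf{Case 1, $|y|+d\le\ell/10$.}
On $\Sigma_t$ we have $|r-\varrho|\le\ell/10$, and so $1+|t-r|\ge4\ell/5$. On the support of $v$ we have $t-r\ge1$. Hence $t-r\ge2\ell/5$ on the intersection of the two sets.

Multiply $v$ by a cutoff in $(t-r)/\ell$ that equals $1$ above $\frac25$ and $0$ below $\frac15$. By \eqref{coer}, the product $g$ satisfies $\|g\|_{L^2}+\ell\|\nabla g\|_{L^2}\lesssim Q^{1/2}$. Thus
\[
\int_{\Sigma_t}v^2\,dx\lesssim\min(d\ell^{-1},\,d^2R\ell^{-2})\,Q .
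\]
If $\ell\ge t/2$, the second bound suffices. If $\ell<t/2$, then $dR\ge\varrho>t/2$, and the first bound suffices.

\medskip
\noindent\textbf{Case 2, $d\ge\ell/20$.}
Now $t\le\varrho+\ell\le20dR$, so $t\min(t,\ell)\lesssim d^2R$. The claim follows from $\|v\|_{L^2}^2\lesssim Q$.

\medskip
\noindent\textbf{Case 3, $|y|\ge\ell/20$.}
Using a smooth cutoff in $r/t$, write $v=v_1+v_2$ with $v_1$ supported in $r\le t/2$ and $v_2$ in $r\ge t/4$. By \eqref{coer}, $\|\nabla v_1\|_{L^2}^2\lesssim Q/t^2$. So \eqref{sh} bounds the contribution of $v_1$ by $Cd^2RQ/t^2$.

Regard $v_2$ as a function of $(r,\omega)$. By \eqref{coer} and $t-r\ge1$,
\[
\|v_2\|_{H^1(\R\times S^2)}^2=\int r^{-2}\big(v_2^2+|\partial_rv_2|^2+|\nabla_\omega v_2|^2\big)\,dx\lesssim Q/t^2 .
\]
On $\Sigma_t$, the quantity $|x-y|^2=r^2+|y|^2-2r\,\omega\cdot y$ lies in an interval of length at most $4d^2R$. Hence, for $r\ge t/4$, the slices of $\Sigma_t$ have area at most
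\[
\alpha=\frac{Cd^2R}{t|y|}.
\]
Moreover $r$ varies in an interval of length at most $\delta=2dR$.

We may assume that $\Sigma_t$ meets the support of $v$. Then $|y|\le t+dR\le2tR$, so $\delta^2/\alpha\lesssim t^2R^2$. Since $dx\le t^2\,dr\,d\omega$ on the support of $v$, Lemma \ref{lcyl} gives
\[
\int_{\Sigma_t}v_2^2\,dx\lesssim\frac{d^2R}{t|y|}\log(tR)\,Q .
\]
This suffices because $|y|\gtrsim\ell$.
\end{proof}

\section{Profile decomposition argument}\label{sprof}
It remains to make the bound in Theorem \ref{tqual} uniform on bounded subsets of $\X$. As in \cite{D4}, we use a profile decomposition. Here the profiles may be translated arbitrarily far in time, so we need the following closure property.

\begin{lemma}\label{lfatou}
If $\|\vec\phi_n\|_\X\le A$ and $\vec\phi_n\rightharpoonup\vec\phi$ in $\HH$, then $\|\vec\phi\|_\X\lesssim A$.
\end{lemma}
\begin{proof}
Write $\vec\phi_n=GH_n$ with $\|H_n\|_\N\lesssim A$. Along a subsequence, each $P_NH_n$ converges weak-$*$ to a finite measure $\mu_N$ on $\R^4$, and $\sum_NN^\kappa\|\mu_N\|\lesssim A$.

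Choose an even function $\varphi$ on $\R^4$ whose Fourier transform is smooth, compactly supported in $\{\xi\neq0\}$, and equal to $1$ on the part of the light cone above the support of the symbol of $P_1$. Put $\varphi_N=N^4\varphi(N\cdot)$ and $H=\sum_N\varphi_N*\mu_N$. Then $\|H\|_\N\lesssim A$.

Let $z$ be a free wave whose data have Fourier transforms in $C_c^\infty(\R^3\setminus\{0\})$. The symplectic pairing of $GH_n$ with $z$ is
\[
\iint H_nz\,dx\,dt=\sum_N\iint(P_NH_n)(\varphi_N*z)\,dx\,dt .
\]
The sum is finite. By the dispersive estimate, each $\varphi_N*z$ is continuous and tends to zero at infinity in $\R^4$. So the pairing converges to $\iint Hz$. Hence $\vec\phi=GH$.
\end{proof}

We use the decomposition of Bahouri and G\'erard \cite{BG} at regularity $s$, as in \cite{DLMM}. It states that a sequence of free waves $z_n$ with data bounded in $\HH$ has a subsequence of the form
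\[
z_n=\sum_{j\le J}T_n^jz^j+r_n^J,\qquad T_n^jz=(\lambda_n^j)^\sigma z\big(\lambda_n^j(t-t_n^j),\lambda_n^j(x-x_n^j)\big),
\]
with the following properties. Each $z^j$ is the weak limit of $(T_n^j)^{-1}z_n$. The data of the $z^j$ are square summable in $\HH$. The remainders satisfy
\[
\sup_J\limsup_n\|r_n^J\|_{\St(\R)}<\infty,\qquad\lim_{J\to\infty}\limsup_n\|r_n^J\|_{Z(\R)}=0 .
\]
For $j\ne k$,
\[
|\log(\lambda_n^j/\lambda_n^k)|+\lambda_n^j\big(|t_n^j-t_n^k|+|x_n^j-x_n^k|\big)\to\infty .
\]
We may assume that $-\lambda_n^jt_n^j$ converges to some $\tau^j\in[-\infty,\infty]$.

Suppose that $u_n$ are solutions with $\|\vec u_n(0)\|_\X\le A$ and $\|u_n\|_{Z(\R)}\to\infty$. Decompose the free waves with the same data. The inverses of the $T_n^j$ are isometries of $\X$, so $z^j\in\X$ by Lemma \ref{lfatou}.

By Theorem \ref{tqual}, there is a global solution $U^j\in\St(\R)$ of \eqref{duh} with $\vec\phi=z^j$ and $t_0=\tau^j$. For large $j$ the small data theory gives $\|U^j\|_\St\lesssim\|z^j\|_\HH$. Hence $\sum_j\|U^j\|_\St^2<\infty$. Put
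\[
U_n^j=T_n^jU^j,\qquad\tilde u_n=\sum_{j\le J}U_n^j+r_n^J .
\]
The data of $\tilde u_n-u_n$ at $t=0$ tend to zero in $\HH$.

Approximate the $U^j$ in $Y\cap Z$ by compactly supported continuous functions. The orthogonality of the parameters then shows that, for $j\ne k$,
\[
\big\||U_n^jU_n^k|^{1/2}\big\|_{Y\cap Z}+\big\||U_n^j|^{p-1}U_n^k\big\|_{Y_*}\to0 .
\]
All exponents in $Y$ and $Z$ are at least $2$. Expanding the square of $\sum_jU_n^j$, we find that $\limsup_n\|\tilde u_n\|_{Y\cap Z}\le M$, with $M$ independent of $J$. Moreover,
\[
\Big\|f\Big(\sum_{j\le J}U_n^j\Big)-\sum_{j\le J}f(U_n^j)\Big\|_{Y_*}\to0 .
\]
Finally, with $U=\sum_{j\le J}U_n^j$, H\"older's inequality gives
\[
\|f(U+r_n^J)-f(U)\|_{Y_*}\lesssim\|U\|_Y\|U\|_Z^{p-2}\|r_n^J\|_Z+\|r_n^J\|_Y\|r_n^J\|_Z^{p-1}.
\]
Thus $\Box\tilde u_n+f(\tilde u_n)$ is as small as we like in $Y_*$ when $J$ and then $n$ are large. By (iii), the norms $\|u_n\|_{Z(\R)}$ are bounded, which is a contradiction. Therefore
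\begin{equation}\label{unif}
\|\vec u(0)\|_\X\le A\quad\Longrightarrow\quad\|u\|_{Z(\R)}\le C(p,A).
\end{equation}

\begin{proof}[Proof of Theorem \ref{tmain}]
By \eqref{unif} and Theorem \ref{tpers}, $\|f(u)\|_\N\le C(p,A)$, and $f(u)$ depends continuously in $\N$ on $\vec u(0)\in\X$. For $t\ge0$,
\[
S(-t)\vec u(t)=\vec u(0)-G\big(1_{[0,t]}f(u)\big),
\]
and there is a similar formula for $t\le0$. By Lemma \ref{lX}, $\vec u$ is bounded and continuous in $\X$, it depends continuously on the data, and $S(-t)\vec u(t)$ converges in $\X$ as $t\to\pm\infty$. The limits $\vec u_\pm$ are bounded by $C(p,A)$ and are continuous functions of $\vec u(0)$.

By \eqref{elem}, elementary waves are uniformly bounded in $L_t^{1/\sigma}L_x^\infty$, because $1/\sigma>1$. The corresponding bound for $u$ follows from \eqref{super} and its time reversal. This proves (1) and (2).

Theorem \ref{tqual} with $t_0=\pm\infty$ shows that $\vec u(0)\mapsto\vec u_\pm$ is a bijection of $\X$. Theorem \ref{tpers} with $t_0=\pm\infty$ shows that its inverse is continuous. If $\|\vec u_\pm\|_\X\le A$, then $\|\vec u(t)\|_\X\le A+1$ at some finite time $t$. Applying (1) from that time bounds $\|\vec u(0)\|_\X$. This proves (3).
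\end{proof}

\end{document}
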